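\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On Brockett's Problem and the Fattorini Criterion\\ for Memoryless Output Stabilization of Parabolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the stabilization of $y'=Ay+Bu$, $z=Cy$, by a memoryless output feedback $u=K(t)z$. The operator $A$ generates an analytic semigroup and has compact resolvent, and there are finitely many inputs and outputs. We determine the best decay rate for every such system.

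In finite dimension this answers a question asked by Brockett in 1999. A controllable and observable system with $CB=0$ is stabilizable if and only if $\tr A<0$. If $CB\neq0$ and there are two independent inputs or two independent outputs, every decay rate can be achieved. In the remaining scalar case, the best exponent is the mean real part of the $j$ rightmost zeros, where $j$ is the least order at which the system is positive.

For parabolic systems we deduce that, under a mild condition on the transfer function, Fattorini's criterion for the actuators and for the sensors is necessary and sufficient. As an application, any steady Navier--Stokes flow is locally stabilized by a periodic gain that links $\ell$ localized sensors directly to $\ell$ localized actuators, where $\ell$ is the largest geometric multiplicity of the eigenvalues to be damped.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec-intro}

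We ask when the linear system
\begin{equation}\label{sys}
y'=Ay+Bu,\qquad z=Cy
\end{equation}
can be stabilized by a feedback law of the form
\begin{equation}\label{law}
u(t)=K(t)z(t).
\end{equation}
The state $y(t)$ belongs to a real Hilbert space $H$ of finite or infinite dimension, and $K(t)$ is a real $m\times p$ matrix chosen independently of the initial state. Such a controller has no access to the state, no internal variable and no record of past measurements. We make two hypotheses.
\begin{enumerate}
\item[$(\mathcal H_1)$] $A$ generates an analytic semigroup on $H$ and has compact resolvent.
\item[$(\mathcal H_2)$] $B\in\cL(\R^m,H)$ and $C\in\cL(H,\R^p)$.
\end{enumerate}
Eigenvectors are taken in the complexification of $H$. For $\sigma\in\R$, the criterion of Fattorini \cite{Fattorini} and Hautus \cite{Hautus} gives one test for the actuators and one for the sensors:
\begin{align}
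A^*\varepsilon=\lambda\varepsilon,\quad \Re\lambda\geq-\sigma,\quad B^*\varepsilon=0\quad&\Longrightarrow\quad\varepsilon=0,\tag{$\mathrm{UC}_\sigma$}\label{UCB}\\
A\varepsilon=\lambda\varepsilon,\quad \Re\lambda\geq-\sigma,\quad C\varepsilon=0\quad&\Longrightarrow\quad\varepsilon=0.\tag{$\mathrm{UC}'_\sigma$}\label{UCC}
\end{align}
Badra and Takahashi \cite{BT} proved that \eqref{UCB} characterizes the stabilizability of $(A+\sigma,B)$ by \emph{state} feedback, and that the number of actuators needed is the largest geometric multiplicity of the eigenvalues with $\Re\lambda\geq-\sigma$. Both tests are necessary for \eqref{law} to work. For finite dimensional $H$, finding a necessary and sufficient condition is the stabilization problem of Brockett \cite{Brockett}.

For $K\in L^1_{\rm loc}$ let $\Phi_K(t,s)$ be the evolution operator of $y'=(A+BK(t)C)y$.

\begin{Definition}
The triple $(A+\sigma,B,C)$ is \emph{stabilizable without memory} if there is $K\in L^1_{\rm loc}([0,\infty);\R^{m\times p})$ such that $e^{\sigma t}\Phi_K(t,s)y\to0$ as $t\to\infty$, for all $s\geq0$ and $y\in H$.
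\end{Definition}

Let $\cS_T$ be the set of operators $\Phi_K(T,0)$ with $K$ piecewise constant, and let $\cS=\bigcup_{T>0}\cS_T$. This is a semigroup of compact operators. The \emph{optimal exponent} is
\begin{equation}\label{lstar}
\lambda^*=\lambda^*(A,B,C)=\inf\Big\{\frac1T\log\|\Phi\|\ \Big|\ T>0,\ \Phi\in\cS_T\Big\}\in[-\infty,\infty).
\end{equation}
We check in Lemma \ref{Lrate} that $(A+\sigma,B,C)$ is stabilizable without memory if and only if $\lambda^*<-\sigma$. In that case $K$ can be taken smooth and periodic, and the decay is exponential.

Our formula for $\lambda^*$ involves two numbers. The first is
$$
\lambda_F=\sup\{\Re\lambda\mid \ker(\lambda-A^*)\cap\ker B^*\neq\{0\}\ \text{ or }\ \ker(\lambda-A)\cap\ker C\neq\{0\}\},
$$
with $\sup\emptyset=-\infty$. Thus \eqref{UCB} and \eqref{UCC} both hold exactly when $\lambda_F<-\sigma$. The second depends on the controllable and observable part of \eqref{sys}. Set
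$$
\mathcal X=\overline{\rm span}\{e^{tA}Bu\mid t\geq0,\ u\in\R^m\},\qquad \mathcal N=\{y\mid Ce^{tA}y=0\ \ \forall t\geq0\},\qquad H_0=\mathcal X/(\mathcal X\cap\mathcal N).
$$
The triple $(A_0,B_0,C_0)$ induced on $H_0$ satisfies $(\mathcal H_1)$ and $(\mathcal H_2)$. It has the same transfer function $G(s)=C(s-A)^{-1}B$, and $C_0B_0=CB$. We put
$$
n=\dim H_0\in\mathbb N\cup\{\infty\},\qquad \lambda_G=\lambda^*(A_0,B_0,C_0),
$$
with $\lambda_G=-\infty$ if $n=0$. Note that $n=\infty$ whenever $G$ is not rational. The system is \emph{minimal} if $\mathcal X=H$ and $\mathcal N=\{0\}$. The induced triple is always minimal.

\begin{Definition}\label{Dpos}
Let $1\leq j\leq n$ be an integer. A \emph{frame of order $j$} of a minimal system is a pair $(V,W)$ with $V\in\cL(\R^j,H)$ injective and $W\in\cL(H,\R^j)$ surjective. The system is \emph{positive of order $j$} if there is a frame of order $j$ such that
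$$
\det(W\Phi V)\geq0\qquad\forall\Phi\in\cS.
$$
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{Main}
Assume $(\mathcal H_1)$ and $(\mathcal H_2)$. Then $\lambda^*=\max(\lambda_F,\lambda_G)$, and for $n\geq1$ the number $\lambda_G$ is given as follows.
\begin{enumerate}
\item If $CB=0$, then $\lambda_G=-\infty$ when $n=\infty$, and $\lambda_G=\frac1n\tr A_0$ when $n<\infty$.
\item If $CB\neq0$ and $\max(\rank B_0,\rank C_0)\geq2$, then $\lambda_G=-\infty$.
\item If $CB\neq0$ and $\rank B_0=\rank C_0=1$, then $G=g\,CB$ for a scalar meromorphic function $g$. Let $\mu_1,\mu_2,\dots$ be its zeros, repeated according to multiplicity and ordered by decreasing real part. Let $j_*$ be the least order at which $(A_0,B_0,C_0)$ is positive. Then
$$
\lambda_G=\frac{\Re\mu_1+\dots+\Re\mu_{j_*}}{j_*}.
$$
The right-hand side means $-\infty$ if there is no such order or if $g$ has fewer than $j_*$ zeros.
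\end{enumerate}
\end{Theorem}

Taking $H=\R^n$ and $\sigma=0$, we obtain the answer to Brockett's question.

\begin{Corollary}\label{CorBrockett}
Let $(A,B,C)$ be a controllable and observable triple of matrices.
\begin{enumerate}
\item If $CB=0$, it is stabilizable without memory if and only if $\tr A<0$.
\item If $CB\neq0$ and $B$ or $C$ has rank at least two, it is stabilizable without memory, at any rate.
\item If $CB\neq0$ and $B$ and $C$ have rank one, it is stabilizable without memory if and only if $\Re(\mu_1+\dots+\mu_j)<0$ for every $j\leq n-1$ such that it is positive of order $j$.
\end{enumerate}
\end{Corollary}

In infinite dimension the trace obstruction disappears, and Fattorini's criterion decides the question.

\begin{Corollary}\label{CorFattorini}
Assume $(\mathcal H_1)$ and $(\mathcal H_2)$. Assume also that there are $v\in\R^m$ and $w\in\R^p$ such that $w^\top CBv=0$ and $w^\top G(s)v$ is not rational. Then $(A+\sigma,B,C)$ is stabilizable without memory if and only if \eqref{UCB} and \eqref{UCC} hold.
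\end{Corollary}

Indeed $n=\infty$ here, and case 3 of Theorem \ref{Main} is excluded because it would give $w^\top Gv=0$. The condition $w^\top CBv=0$ says that some sensor does not respond instantly to some actuator.

We can then count the actuators and sensors that are needed. Let $U$ and $Y$ be real Hilbert spaces, and let $\cB\in\cL(U,H)$ and $\cC\in\cL(H,Y)$ describe where one may act and measure. A choice of $v_1,\dots,v_m\in U$ and $w_1,\dots,w_p\in Y$ defines
\begin{equation}\label{choice}
Bu=\sum_{i=1}^m u_i\,\cB v_i,\qquad Cy=(\la w_i,\cC y\ra)_{1\leq i\leq p}.
\end{equation}

\begin{Theorem}\label{Count}
Assume that $A$ satisfies $(\mathcal H_1)$ and has infinitely many eigenvalues, that $\cB^*$ vanishes on no eigenvector of $A^*$, and that $\cC$ vanishes on no eigenvector of $A$. Assume that $\cC\cB$ is zero or has infinite rank. Let $\ell\geq1$ be the largest geometric multiplicity of the eigenvalues of $A$ with $\Re\lambda\geq-\sigma$. Then there is a choice \eqref{choice} for which $(A+\sigma,B,C)$ is stabilizable without memory if and only if $m\geq\ell$ and $p\geq\ell$.
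\end{Theorem}

So the number of actuators found in \cite{BT} for state feedback is still enough when the state is replaced by equally many instantaneous measurements. Theorem \ref{NS} below applies this to the Navier--Stokes system.

\begin{Remark}\label{Rem1}
Case 3 is a real obstruction. For $A={\rm diag}(1,2)$ and $C=B^\top=(1,1)$ we have $\lambda_F=-\infty$ and $\lambda^*=3/2$. Proposition \ref{Test} turns positivity into explicit inequalities on $g$ when $n<\infty$. It covers order one and order $n-1$ always, and all orders when the zeros are simple and only conjugate zeros share a real part. In particular, write $1/g(s)=s-a-\hat h(s)$, where $\hat h$ is the Laplace transform of an exponential polynomial $h$. For $n=3$ we get
$$
\lambda_G=\begin{cases}\Re\mu_1&\text{if }h\geq0\text{ on }(0,\infty),\\ \frac12\Re(\mu_1+\mu_2)&\text{if this fails and }h\geq0\text{ on }(-\infty,0),\\ -\infty&\text{otherwise.}\end{cases}
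$$
A much simpler criterion cannot be expected. If $\Re\mu_1\geq0>\Re(\mu_1+\mu_2)$, a minimal system is stabilizable exactly when $h$ takes a negative value on $(0,\infty)$. This is the positivity problem for exponential polynomials, whose difficulty is discussed in \cite{Bell}.
\end{Remark}

\begin{Remark}\label{Rem2}
In \cite{BT} the input operator may take values in an extrapolation space $H_{-\gamma}$, which allows boundary controls. If $C$ extends continuously to such a space, our results apply with that space as state space; see Subsection \ref{subheat}. The proofs use compactness and give no bound on the size or on the period of $K$.
\end{Remark}

\medskip
Brockett's question has a substantial literature. Leonov \cite{Leonov} obtained sufficient conditions using slowly switched gains. Moreau and Aeyels \cite{MA} used averaging with high frequency gains, and Allwright, Astolfi and Wong \cite{AAW} used piecewise constant periodic gains. These works settle systems of order two and several classes of order three; see the monograph \cite{LS}. The obstructions coming from the trace and from an invariant cone are known from this literature. In discrete time, periodic memoryless feedback is better understood, thanks to Aeyels and Willems \cite{AW} and to Artstein and Weiss \cite{ArW}. To our knowledge, no necessary and sufficient condition was known in continuous time for systems of arbitrary order.

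\medskip
For parabolic equations, the results that we know of use more than \eqref{law} or many more devices. The feedback laws of \cite{BT}, and recent ones such as \cite{HL,XXZ}, act on the state. The output feedbacks of Schumacher \cite{Schumacher} and Curtain \cite{Curtain} contain a finite dimensional observer, whose order depends on the system. Static laws such as that of Azouani and Titi \cite{AT} use sensors and actuators spread over the domain, in a number that grows with the instability.

\medskip
Our proof has two parts. The first is a general principle: if a minimal system is not positive of any order below $j$, then $\lambda^*$ is at most $1/j$ times the best growth rate of $j$-dimensional volumes. The idea of lowering an exponent by sending an expanded direction into a less expanded one goes back to Ma\~n\'e and to Bochi and Viana \cite{BV}. Bochi and Morris \cite{BM} used it to relate the lower spectral radius of perturbed matrices to domination. Related dichotomies appear in the theory of semigroups in Lie groups \cite{JK,SMT}, and order $j$ positivity is a relative of the notion studied in \cite{WM}. Here we cannot perturb the system and the dimension may be infinite, so the alignment must be produced by the feedback itself. The second part shows that a single actuator--sensor pair without instantaneous response destroys positivity at all orders below $n$.

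\medskip
Section \ref{sec2} contains these two parts. In Section \ref{sec3} we prove Theorems \ref{Main} and \ref{Count}, give the test for positivity, and treat a heat equation with boundary control. Section \ref{sec4} deals with the Navier--Stokes system. The appendix describes the spectrum at high gain.

\section{Minors and singular values of the closed-loop system}\label{sec2}

\subsection{Reduction to a minimal system}

\begin{Lemma}\label{Lrate}
The triple $(A+\sigma,B,C)$ is stabilizable without memory if and only if $\lambda^*<-\sigma$. In that case there are a smooth periodic $K$ and $M,\epsilon>0$ such that $\|\Phi_K(t,s)\|\leq Me^{-(\sigma+\epsilon)(t-s)}$ for $t\geq s$.
\end{Lemma}

\begin{proof}
By Duhamel's formula and Gronwall's lemma, $K\mapsto\Phi_K(T,0)$ is norm continuous on $L^1(0,T)$. In particular $\Phi_K(1,0)$ is compact. If $e^{\sigma t}\Phi_K(t,1)\to0$ strongly, then $e^{\sigma t}\Phi_K(t,0)\to0$ in norm, so $\|\Phi_K(T,0)\|<e^{-\sigma T}$ for some $T$. This inequality persists for a nearby piecewise constant gain, so $\lambda^*<-\sigma$. Conversely, if $\lambda^*<-\sigma$, the same inequality holds for some $T$ and some $K\in C_c^\infty(0,T)$, and we extend $K$ periodically.
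\end{proof}

\begin{Lemma}\label{Lred}
We have $\lambda^*=\max(\lambda_F,\lambda_G)$.
\end{Lemma}

\begin{proof}
By Gelfand's formula, the norm in \eqref{lstar} may be replaced by the spectral radius $\spr$. The spaces $\mathcal X$ and $\mathcal N$ are invariant under $e^{tA}$, the range of $B$ lies in $\mathcal X$, and $C$ vanishes on $\mathcal N$. So each $\Phi\in\cS_T$ preserves the chain $\mathcal X\cap\mathcal N\subset\mathcal X\subset H$. It acts as $e^{TA}$ on $\mathcal X\cap\mathcal N$ and on $H/\mathcal X$. On $H_0$ it acts as the operator $\Phi_0$ obtained from $(A_0,B_0,C_0)$ with the same gain.

The nonzero spectrum of a compact semigroup comes from eigenvalues of its generator. Eigenvectors of $A$ in $\mathcal N$ lie in $\ker C$, and eigenvectors of $A^*$ in $\mathcal X^\perp$ lie in $\ker B^*$. Hence
$$
\spr\Phi\leq\max(e^{T\lambda_F},\spr\Phi_0).
$$
Equality holds, because $\spr\Phi_0\leq\spr\Phi$ and because an eigenvector that violates one of the two tests is an eigenvector of $\Phi$ or $\Phi^*$ with eigenvalue $e^{T\lambda}$.
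\end{proof}

\emph{From here to the end of Subsection \ref{subtest} the system is minimal, and $n=\dim H\geq1$.} We shall use three standard facts.
\begin{enumerate}
\item[(F1)] Analytic semigroups are injective. So the elements of $\cS$ and their adjoints are injective. The adjoints form the semigroup $\cS$ of the minimal system $(A^*,C^*,B^*)$.
\item[(F2)] The product $e^{t_r(A+BK_rC)}\cdots e^{t_1(A+BK_1C)}$ is a real analytic function of its parameters on the connected set $((0,\infty)\times\R^{m\times p})^r$, in operator norm. By splitting factors, any finite subset of $\cS$ fits into one such family.
\item[(F3)] Let $b\in\Ran B$, $c\in\Ran C^*$ and $N=\la c,\cdot\ra b$. Then $N=BKC$ for some $K$. By the Dyson series, $e^{\delta(A+kN/\delta)}\to e^{kN}$ strongly and boundedly as $\delta\to0$. The operators $e^{kN}$, $k\in\R$, are exactly the operators
$$
I+\theta N,\qquad 1+\theta\la c,b\ra>0,
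$$
which we call \emph{impulses}. So any product of impulses and elements of $\cS$ is a strong limit of elements of $\cS$.
\end{enumerate}

Let $\Lambda^jH$ be the $j$-th Hilbert exterior power of $H$. A vector of the form $y_1\wedge\dots\wedge y_j$ is \emph{decomposable}. Such vectors form a closed set and span a dense subspace. A frame $(V,W)$ determines nonzero decomposable vectors $\xi=Ve_1\wedge\dots\wedge Ve_j$ and $\eta=W^*e_1\wedge\dots\wedge W^*e_j$ with
$$
\det(WXV)=\la\Lambda^jX\,\xi,\eta\ra\qquad(X\in\cL(H)),
$$
and every pair of nonzero decomposable vectors arises in this way. If $X$ is compact with singular values $s_1\geq s_2\geq\cdots$, we write
$$
\pi_j(X)=\|\Lambda^jX\|=s_1\cdots s_j,\qquad\pi_0(X)=1.
$$
The spectral radius of $\Lambda^jX$ is the product of the $j$ largest moduli of eigenvalues of $X$, and it is zero if $X$ has fewer than $j$ nonzero eigenvalues. See \cite{Simon} for these facts.

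\subsection{Minors of the closed-loop system}

\begin{Lemma}\label{Lrank}
For every frame $(V,W)$ there is $\Phi\in\cS$ with $\det(W\Phi V)\neq0$.
\end{Lemma}

\begin{proof}
Let $j$ be the order of the frame. Let $\Phi\in\cS$ maximize the rank $r$ of $W\Phi V$, and suppose $r<j$. For small $\tau>0$ the matrix $M=We^{\tau A}\Phi V$ also has rank $r$. Choose nonzero $u,w\in\R^j$ with $Mu=0$ and $M^\top w=0$. The vectors $\Phi Vu$ and $W^*w$ are nonzero. By minimality and analyticity, the two functions
$$
s\mapsto Ce^{sA}\Phi Vu,\qquad s\mapsto B^*e^{(\tau-s)A^*}W^*w
$$
have only isolated zeros in $(0,\tau)$. So there are $s\in(0,\tau)$, $b\in\Ran B$ and $c\in\Ran C^*$ such that the vectors $x=We^{(\tau-s)A}b$ and $y=(e^{sA}\Phi V)^*c$ satisfy $w^\top x\neq0$ and $y^\top u\neq0$. Then $x\notin\Ran M$ and $y\notin\Ran M^\top$. Therefore
$$
We^{(\tau-s)A}(I+\theta N)e^{sA}\Phi V=M+\theta xy^\top
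$$
has rank $r+1$ for $\theta\neq0$. Taking $\theta$ small and using (F3), we contradict the maximality of $r$.
\end{proof}

We record two consequences.

\begin{Lemma}\label{Lescape}
Let $\mathcal V\subset H$ be a subspace of finite dimension less than $n$, and let $b\neq0$. Then $b\notin\Phi\mathcal V$ for some $\Phi\in\cS$.
\end{Lemma}

\begin{proof}
Otherwise the vectors $\Phi^{-1}b$, $\Phi\in\cS$, are defined and span a nonzero subspace $\mathcal V_0\subset\mathcal V$. For $\Psi\in\cS$ we have $\Phi^{-1}b=\Psi((\Phi\Psi)^{-1}b)$, by (F1). So $\mathcal V_0\subset\Psi\mathcal V_0$, and equality holds by dimension. Thus $\mathcal V_0$ is a proper closed subspace invariant under $\cS$. This contradicts Lemma \ref{Lrank} for frames of order one.
\end{proof}

\begin{Lemma}\label{Llimit}
Let $L\neq0$ be a norm limit of real multiples of operators $\Lambda^jX$, $X\in\cL(H)$. Let $\xi,\eta\in\Lambda^jH$ be nonzero and decomposable. Then $\la\Lambda^j\Phi_2\,L\,\Lambda^j\Phi_1\,\xi,\eta\ra\neq0$ for some $\Phi_1,\Phi_2\in\cS$.
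\end{Lemma}

\begin{proof}
Both $L$ and $L^*$ preserve decomposability. Choose a decomposable $\eta_0$ with $L^*\eta_0\neq0$. Lemma \ref{Lrank} gives $\Phi_1$ with $\la\Lambda^j\Phi_1\xi,L^*\eta_0\ra\neq0$. Then $L\Lambda^j\Phi_1\xi$ is nonzero and decomposable, and Lemma \ref{Lrank} gives $\Phi_2$.
\end{proof}

The next statement is the reason why Fattorini's criterion suffices.

\begin{Proposition}\label{Pnil}
Suppose that there are nonzero $b\in\Ran B$ and $c\in\Ran C^*$ with $\la c,b\ra=0$. Then the system is not positive of any order $j<n$.
\end{Proposition}

\begin{proof}
Suppose that $\det(W\Phi V)\geq0$ on $\cS$ for a frame of order $j<n$. Let $N=\la c,\cdot\ra b$. Since $\la c,b\ra=0$, the operator $I+\theta N$ is an impulse for every real $\theta$.

\medskip
{\bf Step 1. A product of three minors vanishes.} For $\Phi_1,\Phi_2,\Phi_3\in\cS$ put
$$
F(\theta,\theta')=\det\big(W\Phi_3(I+\theta'N)\Phi_2(I+\theta N)\Phi_1V\big).
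$$
Since $N$ has rank one, $F$ is affine in each variable. It is nonnegative on $\R^2$ by (F3), so it is constant. Set
\begin{gather*}
M=W\Phi_3\Phi_2\Phi_1V,\qquad\gamma=\la c,\Phi_2b\ra,\\
x_1=W\Phi_3\Phi_2b,\qquad x_2=W\Phi_3b,\qquad y_1=(\Phi_1V)^*c,\qquad y_2=(\Phi_2\Phi_1V)^*c.
\end{gather*}
The matrix in $F$ is $M+(\theta x_1+\theta\theta'\gamma x_2)y_1^\top+\theta'x_2y_2^\top$. Assume that $M$ is invertible and put $m_{il}=y_i^\top M^{-1}x_l$. The determinant formula for a rank two update gives
$$
\frac{F(\theta,\theta')}{\det M}=1+\theta m_{11}+\theta'm_{22}+\theta\theta'\big(m_{11}m_{22}+m_{12}(\gamma-m_{21})\big).
$$
Hence $m_{11}=m_{22}=0$ and $m_{12}(\gamma-m_{21})=0$. Consider
$$
D_0=\det M,\qquad D_-=\det\begin{pmatrix}M&x_2\\ y_1^\top&0\end{pmatrix},\qquad D_+=\det\begin{pmatrix}M&x_1\\ y_2^\top&\gamma\end{pmatrix}.
$$
When $D_0\neq0$ we have $D_-=-D_0m_{12}$ and $D_+=D_0(\gamma-m_{21})$. Therefore
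\begin{equation}\label{three}
D_0D_-D_+=0\qquad\text{on }\cS^3.
\end{equation}

\medskip
{\bf Step 2. None of the three factors vanishes identically.} For $D_0$, fix any $\Phi_1,\Phi_3$ and apply Lemma \ref{Lrank} to the frame $(\Phi_1V,W\Phi_3)$.

For $D_-$, use Lemma \ref{Lrank} at order one to choose $\Phi_1$ and $\Phi_3$ with $y_1\neq0$ and $x_2\neq0$. If $j=1$, then $D_-=-x_2y_1\neq0$. If $j>1$, then $D_-$ is a fixed nonzero multiple of the determinant of the map $y_1^\perp\to\R^j/\R x_2$ induced by $M$. This determinant is $\det(W^-\Phi_2V^-)$ for a frame of order $j-1$, and Lemma \ref{Lrank} applies.

For $D_+$, use Lemma \ref{Lescape} and its dual to choose $\Phi_1$ and $\Phi_3$ with $b\notin\Ran(\Phi_1V)$ and $c\notin\Ran(W\Phi_3)^*$. Then
$$
V^+=\begin{pmatrix}\Phi_1V&b\end{pmatrix},\qquad W^+=\begin{pmatrix}W\Phi_3\\ \la c,\cdot\ra\end{pmatrix}
$$
form a frame of order $j+1$, and $D_+=\det(W^+\Phi_2V^+)$. Lemma \ref{Lrank} applies again.

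By (F2), there is one connected analytic family in $\cS^3$ on which none of $D_0,D_-,D_+$ is identically zero. Their product is then not identically zero, which contradicts \eqref{three}.
\end{proof}

\subsection{Averaging of singular values}

For an integer $1\leq j\leq n$, the best growth rate of $j$-dimensional volumes is
$$
\lambda_j^*=\inf\Big\{\frac1T\log\pi_j(\Phi)\ \Big|\ T>0,\ \Phi\in\cS_T\Big\}.
$$
Since $\pi_j(\Phi)\leq\|\Phi\|^j$, we always have $\lambda^*\geq\lambda_j^*/j$.

\begin{Proposition}\label{Pavg}
If the system is not positive of any order $i<j$, then $\lambda^*=\lambda_j^*/j$.
\end{Proposition}

We first show that any two decomposable vectors can be made nearly orthogonal at a controlled cost. Fix $\alpha\geq0$ such that $e^{-\alpha t}\|e^{tA}\|$ is bounded.

\begin{Lemma}\label{Lconnect}
Assume that the system is not positive of order $i$, and let $\rho>0$. There is a constant $M_\rho$ with the following property. For every integer $\nu\geq1$ and all unit decomposable $\xi,\eta\in\Lambda^iH$, there are $\tau\leq2\nu+M_\rho$ and $\Psi\in\cS_\tau$ such that
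$$
\|\Psi\|\leq M_\rho e^{2\alpha\nu},\qquad|\la\Lambda^i\Psi\,\xi,\eta\ra|\leq e^{-\rho\nu}.
$$
\end{Lemma}

\begin{proof}
The operator $E=\Lambda^ie^A$ is compact. Let $\mathcal K$ be the closure of the set of vectors $E\zeta/\|E\zeta\|$, where $\zeta$ is unit, decomposable and satisfies $\|E\zeta\|\geq e^{-\rho}$. It is a compact set of unit decomposable vectors. Define $\mathcal K'$ in the same way from $E^*$.

Let $(\xi_0,\eta_0)\in\mathcal K\times\mathcal K'$. Neither $(\xi_0,\eta_0)$ nor $(-\xi_0,\eta_0)$ satisfies Definition \ref{Dpos}, so $\Phi\mapsto\la\Lambda^i\Phi\xi_0,\eta_0\ra$ takes both signs on $\cS$. By (F2) there is a compact path in $\cS$ along which it changes sign. The same path works for all nearby pairs, so finitely many paths suffice for $\mathcal K\times\mathcal K'$. Hence every pair $(\xi_0,\eta_0)$ in this set satisfies $\la\Lambda^i\Psi_0\xi_0,\eta_0\ra=0$ for some $\Psi_0\in\cS$ whose norm and duration are bounded in terms of $\rho$.

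Now let $\xi,\eta$ be as in the statement. If $\|E^\nu\xi\|\leq e^{-\rho\nu}$ or $\|E^{*\nu}\eta\|\leq e^{-\rho\nu}$, take $\Psi=e^{\nu A}$. Otherwise there is $1\leq k\leq\nu$ with $\|E^k\xi\|\geq e^{-\rho}\|E^{k-1}\xi\|$, and so $E^k\xi/\|E^k\xi\|\in\mathcal K$. Likewise $E^{*k'}\eta/\|E^{*k'}\eta\|\in\mathcal K'$ for some $1\leq k'\leq\nu$. Take $\Psi=e^{k'A}\Psi_0e^{kA}$, with $\Psi_0$ associated with this pair.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pavg}]
Call $r\in\R^j$ \emph{attainable} if for every $\epsilon>0$ there are $T>0$ and $\Phi\in\cS_T$ with
\begin{equation}\label{att}
\pi_l(\Phi)\leq e^{(r_l+\epsilon)T}\qquad(1\leq l\leq j).
\end{equation}
The attainable vectors form a closed set. Replacing $\Phi$ by its powers, we may take $T$ as large as we like. We put $r_0=0$.

\medskip
{\bf Step 1. One averaging.} Let $r$ be attainable and $1\leq i<j$. Let $r'$ be obtained from $r$ by replacing $r_i$ with $(r_{i-1}+r_{i+1})/2$. We claim that $r'$ is attainable.

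Fix $\epsilon\in(0,1)$ and choose $\rho>0$ with $\rho\epsilon\geq2(r_i-r_i')$. Take $\Phi\in\cS_T$ satisfying \eqref{att}, with $T$ large, and write $\pi_l=\pi_l(\Phi)$. The singular value decomposition of $\Phi$ gives unit decomposable vectors $\xi,\eta$ such that
$$
\Lambda^i\Phi=\pi_i\la\cdot,\eta\ra\xi+R,\qquad\|R\|=s_1\cdots s_{i-1}s_{i+1}=\frac{\pi_{i-1}\pi_{i+1}}{\pi_i}\leq\pi_i.
$$
Let $\Psi\in\cS_\tau$ be given by Lemma \ref{Lconnect} for this pair and for $\nu=\lceil\epsilon T\rceil$. Then $\Phi'=\Phi\Psi\Phi$ belongs to $\cS_{T'}$ with $T'=2T+\tau$. Expanding the product, we find
$$
\pi_i(\Phi')\leq e^{-\rho\nu}\pi_i^2+3\|\Psi\|^i\pi_{i-1}\pi_{i+1},\qquad\pi_l(\Phi')\leq\|\Psi\|^l\pi_l^2\quad(l\neq i).
$$
By \eqref{att} and the choice of $\rho$, as $T\to\infty$,
$$
\log\pi_l(\Phi')\leq2T\big(r_l'+(1+j\alpha)\epsilon\big)+O(1)\quad(1\leq l\leq j),\qquad 2T\leq T'\leq2T(1+\epsilon)+O(1).
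$$
For $T$ large this gives $\log\pi_l(\Phi')\leq(r_l'+\kappa\epsilon)T'$, where $\kappa$ depends only on $r$, $j$ and $\alpha$. The claim follows.

\medskip
{\bf Step 2. Iteration.} Take any $\Phi\in\cS_T$ and put $r_l=T^{-1}\log\pi_l(\Phi)$. This vector is attainable. The numbers $d_l=r_l-lr_j/j$ vanish for $l=0$ and $l=j$, so $|d_l|\leq D\,l(j-l)$ for some $D$. The mean of the values of $l(j-l)$ at $l-1$ and $l+1$ is $l(j-l)-1$. Applying Step 1 for $i=1,\dots,j-1$ in turn therefore replaces $D$ by $(1-j^{-2})D$, and it leaves $r_j$ unchanged. Repeating this and passing to the limit, we see that $(lr_j/j)_{1\leq l\leq j}$ is attainable. Hence $\lambda^*\leq r_j/j$. It remains to take the infimum over $\Phi$.
\end{proof}

\section{Stabilizability without memory}\label{sec3}

\subsection{Proof of Theorem \ref{Main}}

By Lemma \ref{Lred} it remains to compute $\lambda^*$ for a minimal system. We first note two facts about volumes. If $n=\infty$, the singular values of the compact operator $e^A$ tend to zero, so
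\begin{equation}\label{volinf}
\frac{\lambda_j^*}{j}\leq\frac1j\sum_{i=1}^j\log s_i(e^A)\longrightarrow-\infty\qquad(j\to\infty).
\end{equation}
If $n<\infty$, Liouville's formula reads $\det\Phi_K(T,0)=\exp\big(T\tr A+\int_0^T\tr(K(t)CB)\,dt\big)$. Hence
\begin{equation}\label{volfin}
\lambda_n^*=\tr A\quad\text{if }CB=0,\qquad\lambda_n^*=-\infty\quad\text{if }CB\neq0.
\end{equation}

\paragraph{Proof of points 1 and 2.} In both cases there are nonzero $b\in\Ran B$ and $c\in\Ran C^*$ with $\la c,b\ra=0$. If $CB=0$, any pair will do. If one of the two ranges has dimension at least two, it contains a nonzero vector orthogonal to a given vector of the other. By Propositions \ref{Pnil} and \ref{Pavg}, $\lambda^*=\lambda_j^*/j$ for every integer $j\leq n$. We conclude with \eqref{volinf} or \eqref{volfin}.

\paragraph{Proof of point 3.} The operators $BKC$ are now the real multiples of $N=\la c,\cdot\ra b$, where we normalize $\la c,b\ra=1$. So gains are scalar functions $k(t)$, and $g(s)=\la c,(s-A)^{-1}b\ra$.

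If the system is positive of no order, then $n=\infty$, since for $n<\infty$ it is positive of order $n$. Proposition \ref{Pavg} and \eqref{volinf} then give $\lambda^*=-\infty$.

Otherwise let $j=j_*$. By Proposition \ref{Pavg} it suffices to show that
$$
\lambda_j^*=M_j:=\Re\mu_1+\dots+\Re\mu_j.
$$
For $\kappa>0$ let $M_j(\kappa)$ be the sum of the $j$ largest real parts of eigenvalues of $A-\kappa N$, or $-\infty$ if there are fewer than $j$ eigenvalues. Then $\spr\Lambda^je^{T(A-\kappa N)}=e^{TM_j(\kappa)}$. By Lemma \ref{Lgain} in the appendix, $M_j(\kappa)\to M_j$ as $\kappa\to\infty$. The constant gains $k=-\kappa$ therefore give $\lambda_j^*\leq M_j$.

For the converse, let $(V,W)$ be a frame as in Definition \ref{Dpos}. Fix $\Phi_1,\Phi_2\in\cS$ and put $V'=\Phi_1V$ and $W'=W\Phi_2$. We claim that on piecewise constant gains on a fixed interval $[0,T]$, the function
$$
F(k)=\det(W'\Phi_k(T,0)V')
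$$
is nondecreasing. For $t\in(0,T)$ the function $\theta\mapsto\det(W'\Phi_k(T,t)(I+\theta N)\Phi_k(t,0)V')$ is affine. It is nonnegative on $(-1,\infty)$ by (F3), so its slope $d_k(t)$ is nonnegative. By Duhamel's formula, the derivative of $F$ at $k$ in a direction $\tilde k$ is $\int_0^T\tilde k(t)d_k(t)\,dt$. This proves the claim.

Now let $\Phi=\Phi_k(T,0)\in\cS_T$. Take $\kappa>0$ with $k\geq-\kappa$, and put $X=e^{T(A-\kappa N)}$. The claim, applied on $[0,\nu T]$, gives
\begin{equation}\label{compare}
\det(W'\Phi^\nu V')\geq\det(W'X^\nu V')\geq0\qquad(\nu\geq1).
\end{equation}
Suppose $M_j(\kappa)>-\infty$. The compact operator $\Lambda^jX$ then has positive spectral radius, and its powers are dominated by their part in a finite dimensional spectral subspace. So a subsequence of $\Lambda^jX^\nu/\pi_j(X^\nu)$ converges in norm to some $L\neq0$. Choose $\Phi_1,\Phi_2$ by Lemma \ref{Llimit}. Along the subsequence, \eqref{compare} gives a constant $\delta>0$ such that
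$$
\pi_j(\Phi)^\nu\geq\pi_j(\Phi^\nu)\geq\delta\,\pi_j(X^\nu)\geq\delta\,e^{\nu TM_j(\kappa)}.
$$
Hence $T^{-1}\log\pi_j(\Phi)\geq M_j(\kappa)$, which is also true if $M_j(\kappa)=-\infty$. Letting $\kappa\to\infty$, we get $\lambda_j^*\geq M_j$. \qed

\medskip
Corollary \ref{CorBrockett} follows from Lemma \ref{Lrate}. For its third point, note that $g$ has $n-1$ zeros and that $M_j/j$ is nonincreasing in $j$.

\subsection{A test for positivity}\label{subtest}

We stay in case 3 and assume $2\leq n<\infty$. We have $H=\R b\oplus Z$ with $Z=c^\perp$. Write
$$
Ab=ab+q,\qquad Ax=\varphi(x)b+Qx\quad(x\in Z),
$$
with $a\in\R$, $q\in Z$, $\varphi$ a linear form on $Z$, and $Q\in\cL(Z)$. Taking a Schur complement, we get
$$
\frac1{g(s)}=\frac{\det(s-A)}{\det(s-Q)}=s-a-\hat h(s),\qquad h(t)=\varphi(e^{tQ}q).
$$
By minimality the fraction is reduced, so the eigenvalues of $Q$ are $\mu_1,\dots,\mu_{n-1}$.

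\begin{Proposition}\label{Test}
Let $1\leq j\leq n-1$.
\begin{enumerate}
\item The system is positive of order one if and only if $h\geq0$ on $(0,\infty)$.
\item Suppose that $j=n-1$ or $\Re\mu_j>\Re\mu_{j+1}$. Let $h^+$ be the part of $h$ with exponents $\mu_1,\dots,\mu_j$. Put $h_j=h^+$ on $(-\infty,0)$ and $h_j=h^+-h$ on $(0,\infty)$. The system is positive of order $j$ if and only if
$$
\det\big(h_j(s_i-t_l)\big)_{1\leq i,l\leq r}\geq0\qquad\text{for all }r\geq1\text{ and }s_1<t_1<s_2<\dots<s_r<t_r.
$$
For $j=n-1$ this means that $h\geq0$ on $(-\infty,0)$.
\item If $\mu_j$ and $\mu_{j+1}$ are simple, non-real and conjugate, and no other zero has the same real part, then the system is not positive of order $j$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $P_0$ and $P_1$ be the projections associated with $\Lambda^jH=\Lambda^jZ\oplus(b\wedge\Lambda^{j-1}Z)$. Then $\Lambda^j(I+\theta N)=P_0+(1+\theta)P_1$. Let $\widehat A$ be the generator of $\Lambda^je^{tA}$. Its off-diagonal blocks are
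$$
J_-=P_1\widehat AP_0:\ \zeta\mapsto b\wedge\iota_\varphi\zeta,\qquad J_+=P_0\widehat AP_1:\ b\wedge\zeta\mapsto q\wedge\zeta,
$$
where $\iota$ is the interior product. Its diagonal blocks generate the operators $E_0(t)=\Lambda^je^{tQ}P_0$ and $E_1(t)$, where $E_1(t)$ vanishes on $\Lambda^jZ$ and sends $b\wedge\zeta$ to $e^{at}b\wedge\Lambda^{j-1}e^{tQ}\zeta$. A \emph{word} is a finite product of $J_-$, $J_+$ and operators $E_0(t),E_1(t)$ with $t\geq0$.

Let $\mathfrak C$ be the closed convex cone generated by $\{\Lambda^j\Phi\mid\Phi\in\cS\}$. It is closed under products. By (F3) it contains $P_0$ and $P_1$. It therefore contains
$$
J_-=\lim_{t\downarrow0}t^{-1}P_1e^{t\widehat A}P_0,\qquad J_+=\lim_{t\downarrow0}t^{-1}P_0e^{t\widehat A}P_1,\qquad E_i(t)=\lim_{\nu\to\infty}(P_ie^{t\widehat A/\nu}P_i)^\nu.
$$
Conversely, the Dyson series expresses each $\Lambda^j\Phi$ as a sum of integrals of words with positive weights. So $\mathfrak C$ is also the closed convex cone generated by the words.

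Suppose that $\mathfrak C$ contains $L=\la\cdot,\eta_0\ra\xi_0$, with $\xi_0,\eta_0$ nonzero and decomposable. We claim that the system is positive of order $j$ if and only if
\begin{equation}\label{words}
\la Y\xi_0,\eta_0\ra\geq0\qquad\text{for every word }Y.
\end{equation}
Clearly \eqref{words} implies positivity. Conversely, let $(\xi,\eta)$ satisfy Definition \ref{Dpos}. By Lemma \ref{Lrank} there are $Y_1,Y_2\in\mathfrak C$ with $\la Y_2LY_1\xi,\eta\ra\neq0$, and this number is positive. Then \eqref{words} follows from
$$
0\leq\la Y_2LYLY_1\xi,\eta\ra=\la Y\xi_0,\eta_0\ra\,\la Y_2LY_1\xi,\eta\ra.
$$

\emph{Point 1.} For $j=1$ take $L=P_1=\la\cdot,c\ra b$. The nonzero numbers $\la Yb,c\ra$ are products of positive factors and of values $h(t)$, $t\geq0$, and each value $h(t)$ occurs on its own.

\emph{Point 2.} Let $\Pi$ be the spectral projection of $Q$ for $\mu_1,\dots,\mu_j$, extended by $\Pi b=0$. Write $\Pi=VW$ with $WV=I_j$. As $t\to\infty$, $e^{-tM_j}E_0(t)$ tends to $L=\Lambda^j\Pi=\la\cdot,\eta_0\ra\xi_0$, where $(\xi_0,\eta_0)$ corresponds to $(V,W)$. The only words that contribute to \eqref{words} are
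$$
Y=E_0(T-t_r)J_+E_1(t_r-s_r)J_-E_0(s_r-t_{r-1})\cdots J_+E_1(t_1-s_1)J_-E_0(s_1).
$$
The case $r=0$ gives a positive number, and by continuity we may assume $s_1<t_1<\dots<t_r$. Put $x_i=e^{-t_iQ}q$ and $\varphi_i=\varphi\circ e^{s_iQ}$. Up to a positive factor, $Y$ is $E_0(T)$ times the ordered product of the operators $x_i\wedge\iota_{\varphi_i}$. On $\Lambda^jZ$ we have $\Lambda^j(I+\theta x_i\varphi_i)=I+\theta\,x_i\wedge\iota_{\varphi_i}$. So $\la Y\xi_0,\eta_0\ra$ is a positive multiple of the coefficient of $\theta_1\cdots\theta_r$ in
$$
\Delta=\det\big(W(I+\theta_rx_r\varphi_r)\cdots(I+\theta_1x_1\varphi_1)V\big).
$$
Let $\mathsf X$ have columns $x_i$, let $\mathsf F$ have rows $\varphi_i$, let $\Theta={\rm diag}(\theta_i)$, and let $\mathsf L$ be the strictly lower triangular part of $\mathsf{FX}$. The product in $\Delta$ equals $I+\mathsf X(I-\Theta\mathsf L)^{-1}\Theta\mathsf F$. Since $\det(I-\Theta\mathsf L)=1$, we get
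$$
\Delta=\det\big(I+\Theta(\mathsf F\Pi\mathsf X-\mathsf L)\big).
$$
The coefficient is thus $\det(\mathsf F\Pi\mathsf X-\mathsf L)$, and the entries of this matrix are $h_j(s_i-t_l)$. For $j=n-1$ the matrix is triangular with diagonal entries $h(s_i-t_i)$.

\emph{Point 3.} The generator of $E_0(t)$ on $\Lambda^jZ$ has exactly two eigenvalues of largest real part, $M_j\pm i\beta$ with $\beta>0$, and they are simple. So $e^{-tM_j}E_0(t)$ tends to some $L\neq0$ along $t=2\nu\pi/\beta$, and to $-L$ along $t=(2\nu+1)\pi/\beta$. Thus $\pm L\in\mathfrak C$. Positivity for a pair $(\xi,\eta)$ would give $\la Y_2LY_1\xi,\eta\ra=0$ for all $Y_1,Y_2\in\mathfrak C$, which contradicts Lemma \ref{Llimit}.
\end{proof}

\subsection{Minimal number of actuators and sensors}

We prove Theorem \ref{Count}. If $m<\ell$ or $p<\ell$, one of the two tests fails for dimensional reasons. It remains to treat $m=p=\ell$.

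Let $\lambda_\nu$, $\nu\geq1$, be the distinct eigenvalues of $A$. Let $R_\nu\neq0$ be the leading Laurent coefficient of $(s-A)^{-1}$ at $\lambda_\nu$. Then
$$
\Ran R_\nu\subset\ker(\lambda_\nu-A),\qquad\Ran R_\nu^*\subset\ker(\overline{\lambda}_\nu-A^*).
$$
Let $F_\nu\subset Y$ be the finite dimensional space spanned by the real and imaginary parts of the vectors in $\cC\ker(\lambda_\nu-A)$. We use twice the fact that a Hilbert space is not a countable union of proper closed subspaces.

First, $\cB^*R_\nu^*\neq0$ by hypothesis. So we can choose $v_1\in U$ such that $\varepsilon_\nu=R_\nu\cB v_1\neq0$ for all $\nu$. If $\cC\cB$ has infinite rank, we also require $\cC\cB v_1\notin F_\nu$ for all $\nu$. In either case $\cC\varepsilon_\nu\neq0$, and its real and imaginary parts are not both multiples of $\cC\cB v_1$.

Second, we can therefore choose $w_1\in(\cC\cB v_1)^\perp$ with $\la w_1,\cC\varepsilon_\nu\ra\neq0$ for all $\nu$. The function $\la w_1,\cC(s-A)^{-1}\cB v_1\ra$ has a pole at every $\lambda_\nu$, so it is not rational. The hypothesis of Corollary \ref{CorFattorini} thus holds, whatever the other actuators and sensors are.

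Finally, consider the finitely many $\lambda_\nu$ with $\Re\lambda_\nu\geq-\sigma$. In each of their eigenspaces, the subspace annihilated by $\la w_1,\cC\,\cdot\ra$ has dimension at most $\ell-1$. Since $\cC$ is injective on eigenspaces, a vector $w_2$ outside finitely many proper subspaces lowers each of these dimensions that is not yet zero. After choosing $w_2,\dots,w_\ell$ in this way, \eqref{UCC} holds. The same argument with $v_1,\dots,v_\ell$ and $A^*$ gives \eqref{UCB}. We conclude with Corollary \ref{CorFattorini}. \qed

\subsection{A heat equation with one boundary actuator and one sensor}\label{subheat}

Let $a\in L^\infty(0,1)$, and let $c\in C_c^\infty(0,1)$ be nonzero. Consider
\begin{equation}\label{heat}
y_t=y_{xx}+a(x)y,\qquad y(t,0)=k(t)\int_0^1c(x)y(t,x)\,dx,\qquad y(t,1)=0.
\end{equation}
Let $(\lambda_\nu,e_\nu)$ be the normalized Dirichlet eigenpairs of $A=\partial_x^2+a$.

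\begin{Proposition}
There is a smooth periodic $k$ for which all solutions of \eqref{heat} are $o(e^{-\sigma t})$ in $L^2(0,1)$, from any initial time, if and only if $\int_0^1ce_\nu\,dx\neq0$ whenever $\lambda_\nu\geq-\sigma$.
\end{Proposition}

\begin{proof}
Take $H=\mathcal D(A)'$, with $\mathcal D(A)=H^2\cap H_0^1$. The input operator is given by the functional $\phi\mapsto\phi'(0)$, which belongs to $H$. The output operator is bounded on $H$ because $c\in\mathcal D(A)$. We have $CB=c'(0)=0$, and \eqref{UCB} holds because $e_\nu'(0)\neq0$.

The residue of $G$ at $\lambda_\nu$ is $e_\nu'(0)\int ce_\nu$. If $G$ were rational, $c$ would be a finite combination of eigenfunctions. All the functions $A^lc$ would vanish near $0$, hence so would each eigenfunction in the combination, which is impossible. So Corollary \ref{CorFattorini} applies. Decay in $H$ implies decay in $L^2$ by Duhamel's formula, since $k$ is bounded and $\|e^{tA}B\|_{L^2}=O(t^{-3/4})$ as $t\to0$.
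\end{proof}

Thus one scalar gain suffices, however many unstable modes the potential creates.

\section{Stabilizability of the Navier--Stokes system}\label{sec4}

Let $\Omega\subset\R^d$, $d=2$ or $3$, be a smooth bounded connected domain, and let $\omega,\omega'\subset\Omega$ be nonempty open sets. Let $w^S\in(H^2\cap W^{1,\infty}\cap H_0^1)(\Omega)^d$ be a steady solution of the Navier--Stokes system with force $f^S\in L^2(\Omega)^d$. We consider
\begin{equation}\label{NSeq}
\left\{\begin{aligned}
w_t-\Delta w+(w\cdot\nabla)w+\nabla r&=f^S+\sum_{i,l=1}^\ell K_{il}(t)\Big(\int_{\omega'}(w-w^S)\cdot c_l\,dx\Big)\mathbf 1_\omega b_i&&\text{in }(0,\infty)\times\Omega,\\
{\rm div}\,w&=0&&\text{in }(0,\infty)\times\Omega,\\
w&=0&&\text{on }(0,\infty)\times\partial\Omega.
\end{aligned}\right.
\end{equation}
Let $H$ be the space of divergence free fields in $L^2(\Omega)^d$ that are tangent to $\partial\Omega$. Let $\mathbb P$ be the orthogonal projection onto $H$, and put $H^1_\sigma=H\cap H_0^1(\Omega)^d$. The Oseen operator is
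$$
Ay=\mathbb P\big(\Delta y-(w^S\cdot\nabla)y-(y\cdot\nabla)w^S\big),\qquad\mathcal D(A)=H^1_\sigma\cap H^2(\Omega)^d.
$$

\begin{Theorem}\label{NS}
Let $\sigma>0$, and let $\ell\geq1$ be the largest geometric multiplicity of the eigenvalues of $A$ with $\Re\lambda\geq-\sigma$. There are $b_1,\dots,b_\ell\in L^2(\omega)^d$, $c_1,\dots,c_\ell\in L^2(\omega')^d$, a smooth periodic matrix $K(t)$ and constants $\delta,M>0$ with the following property. If $w(0)\in H^1_\sigma$ and $\|w(0)-w^S\|_{H^1}\leq\delta$, then \eqref{NSeq} has a unique global strong solution, and
$$
\|w(t)-w^S\|_{H^1}\leq Me^{-\sigma t}\|w(0)-w^S\|_{H^1}\qquad(t\geq0).
$$
With fewer than $\ell$ actuators or fewer than $\ell$ sensors, $(A+\sigma,B,C)$ is not stabilizable without memory.
\end{Theorem}

\begin{proof}
After shrinking them, we may assume that $\omega$ and $\omega'$ are balls with disjoint closures contained in $\Omega$.

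\medskip
{\bf Step 1. Abstract setting.} Put $\cB=\mathbb P\mathbf 1_\omega$ on $U=L^2(\omega)^d$, and let $\cC$ be the restriction to $\omega'$, with values in $Y=L^2(\omega')^d$. The operator $A$ is a first order perturbation of the Stokes operator, so it satisfies $(\mathcal H_1)$. Its root vectors are complete by Keldysh's theorem \cite[Ch.~V, Thm.~10.1]{GK}, so it has infinitely many eigenvalues.

We check that $\cC\cB$ has infinite rank. Let $c\in\ker(\cC\cB)^*$, that is $\mathbb P(\mathbf 1_{\omega'}c)=0$ in $\omega$. Write $\mathbf 1_{\omega'}c=\mathbb P(\mathbf 1_{\omega'}c)+\nabla\phi$. The function $\phi$ is harmonic in the connected set $\Omega\setminus\overline{\omega'}$ and constant in $\omega$, so we may take $\phi=0$ outside $\overline{\omega'}$. For every harmonic polynomial $\psi$ we then have
$$
\int_{\omega'}c\cdot\nabla\psi\,dx=\int_\Omega\nabla\phi\cdot\nabla\psi\,dx=0.
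$$
So $\ker(\cC\cB)^*$ has infinite codimension.

\medskip
{\bf Step 2. Fattorini's criterion.} Eigenfunctions of $A$ and of $A^*$ solve a stationary Stokes system with bounded coefficients of order zero and one. A solution of such a system that vanishes on a nonempty open subset of a connected domain vanishes identically. This is the unique continuation theorem of Fabre and Lebeau \cite{FL}; it also follows from the local Carleman inequalities in the appendix of \cite{BT}. Hence Theorem \ref{Count} applies. It gives the last assertion, and together with Lemma \ref{Lrate} it gives $b_i$, $c_l$ and a smooth periodic $K$ such that $\|\Phi_K(t,0)\|\leq Me^{-(\sigma+\epsilon)t}$.

\medskip
{\bf Step 3. The nonlinear system.} By parabolic smoothing, some multiple $T$ of the period satisfies $\|\Phi_K(T,0)\|_{\cL(H^1_\sigma)}\leq\frac12e^{-\sigma T}$. Let $\mathcal W=L^2(0,T;\mathcal D(A))\cap H^1(0,T;H)$, which embeds in $C([0,T];H^1_\sigma)$. For $d\leq3$ the map $(y,\tilde y)\mapsto\mathbb P((y\cdot\nabla)\tilde y)$ is bounded from $\mathcal W\times\mathcal W$ to $L^2(0,T;H)$. By maximal regularity and the contraction principle, for small $y(0)=w(0)-w^S$ the difference $y=w-w^S$ exists in $\mathcal W$, is unique, and satisfies
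$$
\sup_{0\leq t\leq T}\|y(t)-\Phi_K(t,0)y(0)\|_{H^1}\leq M'\|y(0)\|_{H^1}^2.
$$
If $M'\delta\leq\frac12e^{-\sigma T}$, then $\|y(T)\|_{H^1}\leq e^{-\sigma T}\|y(0)\|_{H^1}$. Iterating this estimate proves the theorem.
\end{proof}

When the eigenvalues with $\Re\lambda\geq-\sigma$ are geometrically simple, the controller is one sensor connected to one actuator through a periodic scalar gain, whatever the number of unstable modes.

\section{Appendix: eigenvalues at high gain}

We use the notation of the proof of point 3 of Theorem \ref{Main}. The system is minimal, $N=\la c,\cdot\ra b$, $\la c,b\ra=1$, and $g(s)=\la c,(s-A)^{-1}b\ra$.

\begin{Lemma}\label{Lgain}
The function $g$ has finitely many zeros in every right half-plane, and $M_j(\kappa)\to M_j$ as $\kappa\to+\infty$ for every $j$.
\end{Lemma}

\begin{proof}
Let $s_0$ be an eigenvalue of $A$. The system induced on its finite dimensional spectral subspace is controllable and observable, with one input and one output. So the order of the pole of $g$ at $s_0$ equals the algebraic multiplicity of $s_0$.

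By the Weinstein--Aronszajn formula \cite[Ch.~IV, \S6]{Kato}, the order of $1+\kappa g$ at any point is the algebraic multiplicity of that point for $A-\kappa N$ minus its algebraic multiplicity for $A$. Therefore the eigenvalues of $A-\kappa N$ are the zeros of $g+1/\kappa$, with the same multiplicities.

Fix $\rho\in\R$. Since the semigroup is analytic, $sg(s)\to1$ as $|s|\to\infty$ with $\Re s\geq\rho$. Choose $R>2|\rho|$ such that $|sg(s)-1|\leq1/2$ for $|s|\geq R$ and $\Re s\geq\rho$. Then $g$ has no zero in this region. Neither has $g+1/\kappa$ for $\kappa>0$, because a zero would satisfy $|s/\kappa+1|\leq1/2$ and hence $\Re s\leq-|s|/2<\rho$.

Now take $\rho$ different from the real part of every zero of $g$. On the compact set $\{|s|\leq R,\ \Re s\geq\rho\}$, Hurwitz's theorem shows that the zeros of $g+1/\kappa$ converge to those of $g$, with multiplicity. If $g$ has at least $j$ zeros, we take $\rho<\Re\mu_j$ and get $M_j(\kappa)\to M_j$. Otherwise, letting $\rho\to-\infty$ gives $M_j(\kappa)\to-\infty=M_j$.
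\end{proof}

\end{document}
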